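\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[subsection]{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\Inf}{\mathbb{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title[Sidon subsets in abelian groups]{The Koml\'os--Sulyok--Szemer\'edi theorem fails in abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koml\'os, Sulyok and Szemer\'edi proved that any $n$ integers include a Sidon set of size $c\sqrt{n}$. For $n$ elements of an arbitrary group, Babai and S\'os obtained the bound $cn^{1/3}$. We show that their exponent cannot be raised to $1/2$, even for abelian groups: there are $n$-element subsets of $(\Z/8\Z)^m$ in which every Sidon set has size at most $n^{8/17+o(1)}$.
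\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $A$ be a finite set in an abelian group. An \emph{additive quadruple} is a set of four distinct elements which can be labelled $a,b,c,d$ so that $a+b=c+d$. We call a set \emph{Sidon} if it contains no additive quadruple, and write $s(A)$ for the size of the largest Sidon subset of $A$. Other common definitions also forbid certain solutions with repeated elements. Ours is the most permissive, so upper bounds for $s(A)$ apply to all of them.

An interval of $n$ integers has $s(A)=O(\sqrt n)$. A theorem of Koml\'os, Sulyok and Szemer\'edi \cite{kss} says that, up to a constant, nothing is worse than an interval: every $A\subseteq\Z$ satisfies
\begin{equation}\label{kss}
s(A)\geq c|A|^{1/2}.
\end{equation}
The constant was improved by Abbott \cite{abbott}, and recently by Bailleul and Riblet \cite{br}. The bound \eqref{kss} passes at once to torsion-free abelian groups, and it also holds in vector spaces over a fixed finite field (see \S\ref{sec6}).

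The problem of finding large Sidon sets in general groups goes back to Babai and S\'os \cite{bs}, whose work gives $s(A)\geq c|A|^{1/3}$ with no assumption on the ambient group. This leaves the question of whether \eqref{kss}, or at least the bound $s(A)\geq |A|^{1/2-o(1)}$, holds in every abelian group. We show that the answer is no.

\begin{theorem}\label{main}
Let $\eps>0$ and let $n$ be sufficiently large. Then for some $m$ there is a set $A\subseteq(\Z/8\Z)^m$ with $|A|=n$ and $s(A)\leq n^{8/17+\eps}$.
\end{theorem}

Elements of order two are not essential here.

\begin{theorem}\label{odd}
There is an absolute constant $c>0$ with the following property. Let $p$ be a prime and let $n$ be sufficiently large in terms of $p$. Then for some $m$ there is a set $A\subseteq(\Z/p^3\Z)^m$ with $|A|=n$ and $s(A)\leq n^{1/2-c/p^2}$.
\end{theorem}

To our knowledge, no subsets of abelian groups with $s(A)=o(|A|^{1/2})$ were known before. Our sets are sparse, and we do not settle the separate question of whether $s(G)\geq|G|^{1/2-o(1)}$ for every finite abelian group $G$. For that problem see \cite{em} and \cite[\S4]{ffk}.

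The closest earlier work is that of Kohayakawa, Lee, R\"odl and Samotij \cite{klrs} on Sidon subsets of random sets. Our sets are also random, and we analyse them by the container method of Balogh, Morris and Samotij \cite{bms} and Saxton and Thomason \cite{st}. Balogh and Solymosi \cite{bsol} used the same combination for a problem in discrete geometry.

A plain random set runs into the following obstacle, which is the construction used in \cite{st2} to produce many Sidon sets. Let $H$ be a subgroup of $G$, take a Sidon set in $G/H$, and choose one element from each of the corresponding cosets. The result is a Sidon set in $G$, and a random set of density $1/|H|$ meets a positive proportion of these cosets. Thus large Sidon sets in quotients give large Sidon subsets of random sets.

Now take
\[ G=(\Z/p^3\Z)^m,\qquad \pi(x)=px,\qquad V=\ker\pi. \]
Every subgroup $H\leq G$ satisfies $|H\cap V|\geq|H|^{1/3}$. If $A$ is a random \emph{union of cosets of $V$}, then a coset of $H$ has at most $|H|^{2/3}$ independent chances to meet $A$, and the construction above loses a power. Our task is to prove that every other way of building a Sidon set loses a power too.

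Fix an integer $k\geq8$ and $\eps\in(0,1)$, and define $K$, $t$, $w$ and $L$ by
\begin{equation}\label{par}
|G|=K^{3k-1},\qquad t=K^k,\qquad w=K^{k-2+\eps},\qquad L=\log K.
\end{equation}
The set $A$ will have density about $1/w$, and $s(A)$ will be at most about $t$. Call $U\subseteq G$ \emph{transversal} if $\pi$ is injective on $U$. Given a graph $\Gamma$ on $U$, call a subset of $U$ \emph{$\Gamma$-free} if it contains no edge of $\Gamma$. Most of the work goes into the next statement.

\begin{proposition}[Quadruples in transversal sets]\label{key}
Suppose that $p=2$ and $k=8$, or that $p$ is any prime and $k=C_0p^2$, where $C_0$ is a sufficiently large absolute integer. Let $m$ be sufficiently large. If $U\subseteq G$ is transversal, $tw/2\leq|U|\leq tw$, and $\Gamma$ is a graph on $U$ of maximum degree at most $w$, then $U$ contains more than $tw^4$ additive quadruples which are $\Gamma$-free.
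\end{proposition}

The proofs fall into three steps.

\textbf{Step 1} (Popular maps). If the conclusion of Proposition \ref{key} fails, then two random pairs from $U$ with the same sum, or the same difference, are almost always close to each other in a suitable sense. This is shown in \S\ref{sec2}.

\textbf{Step 2} (Torsion). Such behaviour is impossible when $U$ is transversal. We prove this in \S\ref{sec3} for $p=2$, using entropy, and in \S\ref{sec4} for general $p$.

\textbf{Step 3} (Containers). It follows that all Sidon sets in $G$ are covered by a few sets whose images under $\pi$ are small. A union bound then gives both theorems. This is done in \S\ref{sec5}.

\emph{Notation and tools.} We regard $p$, $k$ and $\eps$ as fixed and let $m\to\infty$. Constants implied by $O(\cdot)$ and $\ll$ may depend on the fixed parameters. An event holds \emph{with high probability} if its probability is $1-o(1)$. We write $jB$ for the $j$-fold sumset of a set $B$. We need two standard results on sumsets, for which see \cite[\S2.5 and \S6.5]{tv}.

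\begin{proposition}\label{tools}
Let $B$ be a finite non-empty subset of an abelian group, and let $M\geq2$.

\textup{(i) (Balog--Szemer\'edi--Gowers)} If $x+y=x'+y'$ has at least $|B|^3/M$ solutions in $B^4$, then some $B'\subseteq B$ satisfies $|B'|\geq M^{-C_1}|B|$ and $|B'+B'|\leq M^{C_1}|B'|$. Here $C_1\geq1$ is an absolute constant.

\textup{(ii) (Pl\"unnecke--Ruzsa)} If $|B+B|\leq M|B|$, then $|iB-jB|\leq M^{i+j}|B|$ for all $i,j\geq0$.
\end{proposition}

For a hypergraph $\cH$, let $e(\cH)$ be the number of edges, and let $\Delta_\ell(\cH)$ be the greatest number of edges containing a given set of $\ell$ vertices. The following is the $4$-uniform case of the container lemma of \cite{bms}, in the form stated in \cite[\S3]{survey}.

\begin{proposition}[Container lemma]\label{hcl}
Let $\cH$ be a $4$-uniform hypergraph with $N$ vertices and at least one edge. Suppose that $b,h$ are positive integers and that
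\[ \Delta_\ell(\cH)\leq (b/N)^{\ell-1}e(\cH)/h\qquad(\ell=1,2,3,4). \]
Then there is a family of at most $(N+1)^{3b}$ vertex sets, each of size at most $N-2^{-20}h$, such that every independent set of $\cH$ lies in one of them.
\end{proposition}

\section{Popular translations and reflections.}\label{sec2}

From here to the end of \S\ref{sec4} we suppose that $U$ and $\Gamma$ satisfy the hypotheses of Proposition \ref{key}, but that $U$ contains at most $tw^4$ additive quadruples which are $\Gamma$-free. Put $u=|U|$.

By a \emph{map} we shall mean a translation $x\mapsto x+d$ or a reflection $x\mapsto z-x$ of $G$. The maps form a group, and for any $x,y\in G$ exactly two of them send $x$ to $y$. For a map $g$ put
\[ r(g)=|\{x\in U: gx\in U\}|, \]
and call $g$ \emph{popular} if $r(g)\geq w^2$. The inverse of a popular map is popular. For $x,y\in U$ we write $x\sim y$ if $y=gx$ for some popular $g$.

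\begin{lemma}\label{few}
The sum of $r(g)$ over all popular maps $g$ is $O(uw)$.
\end{lemma}

\begin{proof}
Let $P_g$ be the set of $x\in U$ such that $gx$ lies in $U$ and is neither equal to $x$ nor adjacent to $x$ in $\Gamma$. Then
\[ \sum_g\big(r(g)-|P_g|\big)\leq 2u(w+1), \]
so the maps with $|P_g|<r(g)/2$ contribute $O(uw)$.

Suppose that $g$ is popular and $|P_g|\geq r(g)/2$, and let $x,y\in P_g$. If $g$ is a translation then $x+gy=gx+y$, and if $g$ is a reflection then $x+gx=y+gy$. Thus $\{x,gx,y,gy\}$ is a $\Gamma$-free additive quadruple unless one of $y,gy$ is equal or adjacent to one of $x,gx$. For given $x$ this excludes at most $4(w+1)$ values of $y$, leaving at least $w^2/4$. Each quadruple arises from at most $48$ triples $(g,x,y)$. Hence the sum of $r(g)w^2/8$ over these maps is at most $48tw^4$, and they too contribute $O(tw^2)=O(uw)$.
\end{proof}

Call $x\in U$ \emph{normal} if at most $Lw$ popular maps send $x$ into $U$. By Lemma \ref{few}, all but $O(u/L)$ elements of $U$ are normal, and only $O(uw)=o(u^2)$ pairs satisfy $x\sim y$.

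To a solution of $x+y=x'+y'$ we attach three maps, one for each way of splitting the four entries into two pairs:
\begin{itemize}
\item the reflection which sends $x$ to $y$ and $x'$ to $y'$;
\item the translation which sends $x$ to $x'$ and $y'$ to $y$;
\item the translation which sends $x$ to $y'$ and $x'$ to $y$.
\end{itemize}

\begin{lemma}\label{unpop}
There are $O(uw^3)$ solutions of $x+y=x'+y'$ in $U^4$ for which none of the three attached maps is popular.
\end{lemma}

\begin{proof}
At most $24tw^4=O(uw^3)$ solutions come from $\Gamma$-free additive quadruples. In any other solution two entries are equal or adjacent. There are at most $6u(w+1)$ choices for the positions and values of these entries, and they determine one of the attached maps. As this map is not popular, there are fewer than $w^2$ choices for the remaining two entries.
\end{proof}

Now let $(x,y)$ be uniformly distributed on $U^2$, and put
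\[ Z_+=x+y,\qquad Z_-=x-y. \]
For a sign $\sigma=\pm1$, a \emph{$\sigma$-copy} of $(x,y)$ is a pair $(x',y')$ chosen uniformly among the solutions in $U^2$ of $x'+\sigma y'=Z_\sigma$. Each copy is itself uniformly distributed on $U^2$. When several copies are taken, they are conditionally independent given $(x,y)$. Put
\[ R=\frac{u^2}{L|G|}, \]
and let $E$ be the event that, for both signs $\sigma$, the equation $x'+\sigma y'=Z_\sigma$ has at least $R$ solutions in $U^2$. It fails with probability at most $2R|G|/u^2=2/L$.

\begin{lemma}\label{align}
Let $(x',y')$ be a $\sigma$-copy. With high probability there is a popular map $g$ such that one of $(x',y')$ and $(y',x')$ equals $(gx,g^{-\sigma}y)$.
\end{lemma}

\begin{proof}
We have $x+y=x'+y'$ if $\sigma=1$, and $x+y'=x'+y$ if $\sigma=-1$. On the event $E$, each value of $(x,y,x',y')$ has probability at most $1/(u^2R)$. By Lemma \ref{unpop}, the probability that $E$ holds and no attached map is popular is
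\[ \ll\frac{uw^3}{u^2R}\ll\frac{L|G|}{t^3}=\frac LK=o(1). \]
One of the attached maps sends $x$ to $y$, and with high probability it is not popular. If $\sigma=1$, the other two satisfy $(gx,g^{-1}y)=(x',y')$ and $(gx,g^{-1}y)=(y',x')$ respectively. If $\sigma=-1$, they are a translation with $(gx,gy)=(x',y')$ and a reflection with $(gx,gy)=(y',x')$.
\end{proof}

Define the \emph{alignment} $(a,b)$ of a $\sigma$-copy $(x',y')$ to be $(x',y')$ if this pair has the form $(gx,g^{-\sigma}y)$ with $g$ popular, and $(y',x')$ otherwise. Thus $a\sim x$ and $b\sim y$ with high probability. The relation $\sim$ need not be transitive, but the parameters \eqref{par} have been chosen so that it behaves transitively on aligned copies.

We express this in terms of Shannon entropy $\Ent$. All entropies and mutual informations are \emph{taken to base $K$}. In particular, a random variable with boundedly many values has entropy $o(1)$.

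\begin{proposition}\label{close}
Let $(a,b)$ be the alignment of a $\sigma$-copy, and let $(a',b')$ be the alignment of a further copy, of either sign $\sigma'$. Then
\[ \Ent(a'\mid a)\leq\log_Kw+o(1),\qquad \Ent(b'\mid b)\leq\log_Kw+o(1). \]
\end{proposition}

\begin{proof}
With high probability $E$ holds, $x$ and $y$ are normal, and
\[ (a,b)=(gx,g^{-\sigma}y),\qquad (a',b')=(hx,h^{-\sigma'}y) \]
for popular maps $g,h$. Let us count the outcomes of this kind in which $a\not\sim a'$. There are at most $u$ choices for $y$. Since $y$ is normal and the popular maps $g^{-\sigma}$ and $h^{-\sigma'}$ send it into $U$, there are then at most $(Lw)^2$ choices for $(g,h)$. The map $hg^{-1}$ sends $a$ to $a'$, so it is not popular. This leaves fewer than $w^2$ choices for $a$, and hence for $x$. Finally there are at most four ways to recover the copies from their alignments.

Each such outcome has probability at most $1/(u^2R^2)$, so their total probability is at most
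\[ \frac{4L^2w^4}{uR^2}=\frac{4L^4w^4|G|^2}{u^5}\ll\frac{L^4|G|^2}{t^5w}=L^4K^{-\eps}=o(1). \]
Also $a$ is normal with high probability, because it is one of two uniformly distributed elements of $U$. So the event that $a$ is normal and $a\sim a'$ has probability $1-o(1)$, and on this event there are at most $Lw$ possibilities for $a'$ once $a$ is known. Therefore
\[ \Ent(a'\mid a)\leq\log_K2+\log_K(Lw)+o(1)\log_Ku=\log_Kw+o(1). \]
The proof for $b'$ is the same, except that one chooses $x$ first, then $(g,h)$, and then $b$, using the map $h^{-\sigma'}g^{\sigma}$ which sends $b$ to $b'$.
\end{proof}

\section{The entropy argument.}\label{sec3}

In this section we prove Proposition \ref{key} when $p=2$ and $k=8$. Transversality now says that an element of $U$ is determined by its double. We shall estimate $\Ent(4x\mid Z_+)$ from both sides, using the identities
\begin{equation}\label{ids}
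Z_++Z_-=2x,\qquad 2Z_-=4x-2Z_+,\qquad 4Z_-=4Z_+.
\end{equation}
The last of these holds because $G$ has exponent $8$. Our use of conditionally independent copies follows the entropic sumset calculus of Tao \cite{tao}, though we need only the basic inequalities of information theory.

Put
\[ \nu=14+\eps,\qquad \omega=6+\eps,\qquad \rho=2\nu-23=5+2\eps,\qquad \eta=23-2\nu+2\omega=7. \]
Then $\log_Ku=\nu+o(1)$, $\log_Kw=\omega$ and $\log_K|G|=23$. In particular
\begin{equation}\label{fibre}
\Ent(x\mid Z_\sigma)=\Ent(x,y)-\Ent(Z_\sigma)\geq\rho-o(1).
\end{equation}

For each sign $\sigma$ take two $\sigma$-copies $Q_\sigma,Q'_\sigma$, with alignments $(a_\sigma,b_\sigma)$ and $(a'_\sigma,b'_\sigma)$. Let $\beta$ record which of the four copies were reversed in forming the alignments. Since $\beta$ takes at most $16$ values, conditioning on it changes any entropy by $o(1)$. Define
\[ \Lambda_\sigma=(a_\sigma,b'_\sigma). \]
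Note that the two entries come from different copies. As a result $\Lambda_\sigma$ locates $(x,y)$ roughly, but reveals neither $Z_+$ nor $Z_-$.

\begin{lemma}\label{three}
For each sign $\sigma$ we have
\begin{align}
\Ent(Z_{-\sigma}\mid\Lambda_\sigma)&\leq\eta+o(1),\label{e1}\\
\Ent(Z_{-\sigma}\mid Z_\sigma,\Lambda_\sigma)&\geq\rho-o(1),\label{e2}\\
\Ent(2Z_\sigma\mid\Lambda_\sigma)&\geq\rho-o(1).\label{e3}
\end{align}
\end{lemma}

\begin{proof}
By Proposition \ref{close},
\[ \Ent(Q_{-\sigma}\mid\Lambda_\sigma)\leq\Ent(a_{-\sigma}\mid a_\sigma)+\Ent(b_{-\sigma}\mid b'_\sigma)+\Ent(\beta)\leq2\omega+o(1). \]
The variable $\Lambda_\sigma$ is a function of $(x,y,Q_\sigma,Q'_\sigma)$, and the distribution of $Q_{-\sigma}$ given these depends only on $Z_{-\sigma}$. So $Q_{-\sigma}$ and $\Lambda_\sigma$ are conditionally independent given $Z_{-\sigma}$, and the data processing inequality gives
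\[ \Inf(Z_{-\sigma};\Lambda_\sigma)\geq\Inf(Q_{-\sigma};\Lambda_\sigma)\geq2\nu-2\omega-o(1). \]
Since $\Ent(Z_{-\sigma})\leq23$, this proves \eqref{e1}.

By \eqref{ids} and transversality, $Z_+$ and $Z_-$ together determine $x$. Also $(Q_\sigma,Q'_\sigma,\beta)$ determines $(Z_\sigma,\Lambda_\sigma)$. Hence
\[ \Ent(Z_{-\sigma}\mid Z_\sigma,\Lambda_\sigma)\geq\Ent(x\mid Q_\sigma,Q'_\sigma,\beta)\geq\Ent(x\mid Q_\sigma,Q'_\sigma)-o(1). \]
The last entropy equals $\Ent(x\mid Z_\sigma)$, so \eqref{e2} follows from \eqref{fibre}.

Finally, $\Lambda_\sigma$ and $\beta$ specify one entry of each of $Q_\sigma$ and $Q'_\sigma$, together with its position. If $2Z_\sigma$ is known as well, then so are the doubles of the other two entries, and by transversality so are those entries themselves. Thus
\begin{align*}
\Ent(2Z_\sigma,\Lambda_\sigma,\beta)\geq\Ent(Q_\sigma,Q'_\sigma)&=\Ent(x,y)+\Ent(x\mid Z_\sigma)\\
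&\geq2\nu+\rho-o(1).
\end{align*}
Subtracting $\Ent(\Lambda_\sigma)\leq2\nu+o(1)$ gives \eqref{e3}.
\end{proof}

\begin{lemma}\label{lower}
We have $\Ent(4x\mid Z_+)\geq2\rho-\eta-o(1)$.
\end{lemma}

\begin{proof}
By \eqref{ids}, the pair $(Z_+,4x)$ determines $2Z_-$. The chain rule, \eqref{e2} and \eqref{e3} therefore give
\begin{align*}
\Ent(Z_+,4x\mid\Lambda_-)&=\Ent(2Z_-\mid\Lambda_-)+\Ent(Z_+,4x\mid2Z_-,\Lambda_-)\\
&\geq\Ent(2Z_-\mid\Lambda_-)+\Ent(Z_+\mid Z_-,\Lambda_-)\geq2\rho-o(1).
\end{align*}
The left-hand side is at most $\Ent(Z_+\mid\Lambda_-)+\Ent(4x\mid Z_+)$. Now apply \eqref{e1}.
\end{proof}

\begin{lemma}\label{upper}
We have $\Ent(4x\mid Z_+)\leq\omega+\eta-2\rho+o(1)$.
\end{lemma}

\begin{proof}
By \eqref{ids}, $4Z_+$ is a function of $Z_-$. Hence
\begin{align*}
\Ent(Z_-\mid\Lambda_+)&=\Ent(4Z_+\mid\Lambda_+)+\Ent(Z_-\mid4Z_+,\Lambda_+)\\
&\geq\Ent(4Z_+\mid\Lambda_+)+\Ent(Z_-\mid Z_+,\Lambda_+).
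\end{align*}
With \eqref{e1} and \eqref{e2} this gives $\Ent(4Z_+\mid\Lambda_+)\leq\eta-\rho+o(1)$. On the other hand $\Ent(Z_+\mid\Lambda_+)\geq\rho-o(1)$ by \eqref{e3}. Subtracting, we obtain
\[ \Ent(Z_+\mid4Z_+,\Lambda_+)\geq2\rho-\eta-o(1). \]
Since $Z_+=a'_++b'_+$ and $\Lambda_+=(a_+,b'_+)$, the left-hand side is equal to $\Ent(a'_+\mid4a'_+,a_+,b'_+)$, which is at most $\Ent(a'_+\mid4a'_+,a_+)$. By Proposition \ref{close}, it follows that
\[ \Ent(4a'_+\mid a_+)=\Ent(a'_+\mid a_+)-\Ent(a'_+\mid4a'_+,a_+)\leq\omega+\eta-2\rho+o(1). \]

It remains to compare this with $\Ent(4x\mid Z_+)$. Let $x''$ be the first entry of $Q'_+$. The pair $(Q_+,\beta)$ determines $a_+$ and $Z_+$, and it tells us whether $a'_+$ is $x''$ or $Z_+-x''$. Therefore
\[ \Ent(4a'_+\mid a_+)\geq\Ent(4x''\mid Q_+,\beta)\geq\Ent(4x''\mid Q_+)-o(1), \]
and $\Ent(4x''\mid Q_+)=\Ent(4x\mid Z_+)$ by the definition of a copy.
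\end{proof}

Lemmas \ref{lower} and \ref{upper} say that
\[ 3+4\eps-o(1)\leq\Ent(4x\mid Z_+)\leq3-3\eps+o(1). \]
This is false for large $m$, and so Proposition \ref{key} holds for $p=2$ and $k=8$.

\section{The case of a general prime.}\label{sec4}

For general $p$ we replace the identities \eqref{ids} by the observation that a large transversal set cannot have small doubling.

\begin{lemma}\label{doubling}
Let $M\geq2$. If $B\subseteq G$ is transversal and $|B+B|\leq M|B|$, then $|B|\leq M^{4p^2+2}$.
\end{lemma}

\begin{proof}
We may assume that $B$ is non-empty. Let $Y=(p^2B-p^2B)\cap V$, where $p^2B$ is the iterated sumset. The translates $x+Y$, $x\in B$, lie in distinct cosets of $V$. By Proposition \ref{tools}(ii),
\[ |B||Y|=|B+Y|\leq M^{2p^2+1}|B|. \]
It is therefore enough to show that $|B|\leq|Y|^2$. For $x,x'\in B$ we have $p^2x-p^2x'\in Y$, since $G$ has exponent $p^3$. So $p^2x$ takes at most $|Y|$ values on $B$. If $p^2x=p^2x'$, then $px-px'$ lies both in $V$ and in $pB-pB\subseteq p^2B-p^2B$. So for each value of $p^2x$ there are at most $|Y|$ values of $px$. Finally, $px$ determines $x$.
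\end{proof}

We return to the setting of \S\ref{sec2}. Let $D$ be the set of $d\in G$ for which translation by $d$ is popular. Lemma \ref{few} gives $|D|\ll u/w\leq t$.

Let $(x',y')$ be a copy of sign $+1$. The proof of Lemma \ref{align} shows that, with high probability, $x'-x$ or $y'-x$ lies in $D$. By the symmetry between $x'$ and $y'$, the probability that $E$ holds and $x'-x\in D$ is at least $1/3$. Given that $Z_+=z$, the elements $x$ and $x'$ are independent and uniform on $U\cap(z-U)$. We may thus choose $z$ so that the set $B=U\cap(z-U)$ has size at least $R$, and at least $|B|^2/3$ ordered pairs from $B$ have their difference in $D$.

Now $R\gg K^{k-3+2\eps}/L$. So for large $m$ we have $|B|\geq K^{k-3}$, and by the Cauchy--Schwarz inequality the number of solutions of $x_1+x_2=x_3+x_4$ in $B^4$ is at least
\[ \frac{|B|^4}{9|D|}\geq\frac{R}{9|D|}|B|^3\geq K^{-3}|B|^3. \]
Proposition \ref{tools}(i) provides $B'\subseteq U$ with $|B'|\geq K^{k-3-3C_1}$ and $|B'+B'|\leq K^{3C_1}|B'|$. As $B'$ is transversal, Lemma \ref{doubling} gives
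\[ k-3-3C_1\leq3C_1(4p^2+2). \]
This is false for $k=C_0p^2$ when $C_0$ is large enough. The proof of Proposition \ref{key} is complete.\qed

\section{A container argument.}\label{sec5}

We now deduce Theorems \ref{main} and \ref{odd}. Let $p$ and $k$ be as in Proposition \ref{key}, and let $m$ be large. The \emph{fibres} of a set $B\subseteq G$ are its non-empty intersections with cosets of $V$. In the next proof we select a well-distributed family of quadruples greedily, a device which we take from Morris and Saxton \cite{ms}.

\begin{lemma}\label{step}
Let $B\subseteq G$ satisfy $|\pi(B)|\geq tw$, and suppose that for some positive integer $f$ all fibres of $B$ have size in $[f,2f)$. Then there is a family of $\exp(O(tL))$ subsets of $B$, each of size at most $(1-\delta)|B|$, such that every Sidon subset of $B$ lies in one of them. Here $\delta=2^{-32}$.
\end{lemma}

\begin{proof}
Put $N=|B|$ and $\gamma=1/1000$. Let $\cH$ be a family of additive quadruples in $B$ which is maximal subject to
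\[ \Delta_1(\cH)\leq\lceil(N/t)^3\rceil,\qquad \Delta_2(\cH)\leq\lceil(N/t)^2\rceil. \]
Call a point or a pair \emph{saturated} if its degree attains the relevant bound. By maximality, every additive quadruple in $B$ which contains no saturated point or pair belongs to $\cH$.

We claim that $e(\cH)\geq\gamma N^4/t^3$. Suppose not. Then there are at most $4\gamma N$ saturated points and at most $6\gamma N^2/t$ saturated pairs. Choose $\lfloor tw\rfloor$ distinct fibres of $B$ uniformly at random, and then a uniformly random point from each, independently. This gives a transversal set $U_0$. Any $j$ given distinct points of $B$ all lie in $U_0$ with probability at most
\[ \Big(\frac{tw}{f|\pi(B)|}\Big)^j\leq\Big(\frac{2tw}{N}\Big)^j. \]
The expected numbers of saturated points, saturated pairs and edges of $\cH$ in $U_0$ are thus at most $8\gamma tw$, $24\gamma tw^2$ and $16\gamma tw^4$. By Markov's inequality we can fix $U_0$ so that each number is at most four times the stated bound.

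Delete from $U_0$ the saturated points, and the points lying in more than $w$ saturated pairs inside $U_0$. At most $32\gamma tw+192\gamma tw$ points are lost, so the remaining set $U$ satisfies $tw/2\leq|U|\leq tw$. The saturated pairs form a graph $\Gamma$ on $U$ of maximum degree at most $w$. Every $\Gamma$-free additive quadruple in $U$ belongs to $\cH$, so there are at most $64\gamma tw^4<tw^4$ of them. This contradicts Proposition \ref{key}, and the claim follows.

Three points lie in at most three additive quadruples, and $N/t\geq w$. Hence $\Delta_\ell(\cH)\leq2(N/t)^{4-\ell}$ for $\ell=1,2,3,4$. Proposition \ref{hcl} therefore applies with $b=\lceil t\rceil$ and $h=\lfloor\gamma N/2\rfloor$. Since Sidon subsets of $B$ are independent in $\cH$, the lemma follows.
\end{proof}

\begin{proposition}\label{containers}
There is a family $\mathcal C$ of $\exp(O(tL^4))$ subsets of $G$ such that every Sidon set in $G$ lies in a member of $\mathcal C$, and $|\pi(C)|\ll Ltw$ for every $C\in\mathcal C$.
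\end{proposition}

\begin{proof}
Let $J=\lfloor\log_2|V|\rfloor+1=O(L)$. For $C\subseteq G$ define
\[ \Phi(C)=\sum_F\log(1+|F|), \]
where $F$ runs over the fibres of $C$. Then $|\pi(C)|\log2\leq\Phi(C)\leq J|\pi(C)|$.

Suppose that $|\pi(C)|\geq Jtw$. For some power of two $f$, at least $|\pi(C)|/J$ fibres of $C$ have size in $[f,2f)$. Let $B$ be their union, and apply Lemma \ref{step}. Every Sidon subset of $C$ lies in one of the $\exp(O(tL))$ sets $C'=(C\setminus B)\cup B'$, where $B'$ runs over the family given by that lemma.

Each $C'$ is obtained by deleting at least $\delta f|\pi(B)|$ points of $B$. Deleting a point from a fibre of size less than $2f$ lowers $\Phi$ by at least $1/(2f)$. Consequently
\[ \Phi(C')\leq\Phi(C)-\frac{\delta|\pi(C)|}{2J}\leq\Big(1-\frac{\delta}{2J^2}\Big)\Phi(C). \]

Start from $C=G$, and repeat this replacement for as long as $|\pi(C)|\geq Jtw$. We have $\Phi(G)\leq|G|$, and $\Phi(C)\geq1$ whenever a replacement is made. So every branch of the process ends after $O(J^2\log|G|)=O(L^3)$ steps. The sets at which it ends form the required family.
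\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{odd}]
Form $X\subseteq\pi(G)$ by including each element independently with probability $1/w$, and put $T=\lceil tL^5\rceil$. For each $C\in\mathcal C$,
\[ \mathbb P\big(|X\cap\pi(C)|\geq T\big)\leq\Big(\frac{e|\pi(C)|}{wT}\Big)^T\leq e^{-T}. \]
By Proposition \ref{containers} and the union bound, with high probability $|X\cap\pi(C)|<T$ for every $C\in\mathcal C$. Since $|\pi(G)|/w=|G|^{2/3}/w\to\infty$, Chebyshev's inequality shows that $|X|\geq|\pi(G)|/(2w)$ with high probability. Fix $X$ with both properties, and let $A_0=\pi^{-1}(X)$. Then
\[ |A_0|\geq\frac{|G|}{2w}=\tfrac12K^{2k+1-\eps}. \]

Let $S\subseteq A_0$ be a Sidon set. It lies in some $C\in\mathcal C$, so $|\pi(S)|<T$. Split each fibre of $S$ into disjoint ordered pairs, leaving at most one point over. The differences of all these pairs lie in $V$, and they are distinct because $S$ is Sidon. As $|V|=|G|^{1/3}\leq t$, we conclude that
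\[ |S|\leq|\pi(S)|+2|V|\ll K^kL^5. \]

Given a large $n$, take the least $m$ for which $\frac12K^{2k+1-\eps}\geq n$, and let $A$ consist of any $n$ elements of $A_0$. Increasing $m$ by one multiplies $K$ by a constant, so $K^{2k+1-\eps}\ll n$ and
\[ s(A)\ll n^{k/(2k+1-\eps)}\log^5n. \]
For Theorem \ref{main} we may assume $\eps<1$. Take $p=2$ and $k=8$, and note that $8/(17-\eps)<8/17+\eps$. For Theorem \ref{odd} take $k=C_0p^2$ and $\eps=1/2$, so that the exponent is $1/2-1/(8k+2)$.
\end{proof}

\section{Further remarks on torsion.}\label{sec6}

The modulus $p^3$ in Theorem \ref{odd} cannot be replaced by $p$. We include the standard argument for comparison.

\begin{proposition}
If $A$ is a set of $n\geq1$ elements of a vector space over $\F_p$, then $s(A)\geq\sqrt n/(2p)$.
\end{proposition}

\begin{proof}
Choose a power $q>1$ of $p$ with $n\leq q^2\leq p^2n$. A uniformly random $\F_p$-linear map from the span of $A$ to $\F_q^2$ identifies fewer than $n/2$ pairs of points of $A$ on average. So some such map $\phi$ is injective on a set $A'\subseteq A$ of size at least $n/2$.

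The graph of $x\mapsto x^2$ (for $p$ odd) or of $x\mapsto x^3$ (for $p=2$) is a Sidon set in $\F_q^2$. Indeed, the sum of two distinct points on it determines the sum and the product of their first coordinates. Its $q$ vertical translates partition $\F_q^2$, so one of them contains at least $n/(2q)$ points of $\phi(A')$. Their preimages in $A'$ form a Sidon set.
\end{proof}

In $(\Z/p^2\Z)^m$ the subgroup $V$ has order $|G|^{1/2}$, so the bound $|S|\leq|\pi(S)|+2|V|$ is too weak to be of use. In $(\Z/6\Z)^m$ every subgroup has a complement, and the mechanism described in \S\ref{sec1} is absent. This suggests the first of our two questions.

\begin{question}
Does $s(A)\geq|A|^{1/2-o(1)}$ hold, uniformly in $m$, for subsets of $(\Z/4\Z)^m$? Does it hold for subsets of $(\Z/6\Z)^m$?
\end{question}

Let $\alpha$ be the supremum of the exponents $\theta$ such that $s(A)\geq|A|^\theta$ for all sufficiently large finite subsets $A$ of abelian groups. The bound of Babai and S\'os and Theorem \ref{main} give $1/3\leq\alpha\leq8/17$. We have no reason to believe that the upper bound is sharp.

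\begin{question}
What is the value of $\alpha$?
\end{question}

\begin{thebibliography}{99}

\bibitem{abbott} H.~L.~Abbott, \emph{Sidon sets}, Canad. Math. Bull. \textbf{33} (1990), 335--341.

\bibitem{bs} L.~Babai and V.~T.~S\'os, \emph{Sidon sets in groups and induced subgraphs of Cayley graphs}, European J. Combin. \textbf{6} (1985), 101--114.

\bibitem{br} A.~Bailleul and R.~Riblet, \emph{On the largest Sidon subset in a finite subset of $\mathbb R^N$}, arXiv:2605.03181.

\bibitem{bms} J.~Balogh, R.~Morris and W.~Samotij, \emph{Independent sets in hypergraphs}, J. Amer. Math. Soc. \textbf{28} (2015), 669--709.

\bibitem{survey} J.~Balogh, R.~Morris and W.~Samotij, \emph{The method of hypergraph containers}, Proceedings of the International Congress of Mathematicians (Rio de Janeiro, 2018); arXiv:1801.04584.

\bibitem{bsol} J.~Balogh and J.~Solymosi, \emph{On the number of points in general position in the plane}, Discrete Analysis 2018:16.

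\bibitem{em} S.~Eberhard and F.~Manners, \emph{The apparent structure of dense Sidon sets}, Electron. J. Combin. \textbf{30} (2023), Paper 1.33.

\bibitem{ffk} A.~Forey, J.~Fres\'an and E.~Kowalski, \emph{Sidon sets in algebraic geometry}, arXiv:2301.12878.

\bibitem{klrs} Y.~Kohayakawa, S.~J.~Lee, V.~R\"odl and W.~Samotij, \emph{The number of Sidon sets and the maximum size of Sidon sets contained in a sparse random set of integers}, Random Structures Algorithms \textbf{46} (2015), 1--25.

\bibitem{kss} J.~Koml\'os, M.~Sulyok and E.~Szemer\'edi, \emph{Linear problems in combinatorial number theory}, Acta Math. Acad. Sci. Hungar. \textbf{26} (1975), 113--121.

\bibitem{ms} R.~Morris and D.~Saxton, \emph{The number of $C_{2\ell}$-free graphs}, Adv. Math. \textbf{298} (2016), 534--580.

\bibitem{st} D.~Saxton and A.~Thomason, \emph{Hypergraph containers}, Invent. Math. \textbf{201} (2015), 925--992.

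\bibitem{st2} D.~Saxton and A.~Thomason, \emph{Online containers for hypergraphs, with applications to linear equations}, J. Combin. Theory Ser. B \textbf{121} (2016), 248--283.

\bibitem{tao} T.~Tao, \emph{Sumset and inverse sumset theory for Shannon entropy}, Combin. Probab. Comput. \textbf{19} (2010), 603--639.

\bibitem{tv} T.~Tao and V.~H.~Vu, \emph{Additive combinatorics}, Cambridge Studies in Advanced Mathematics \textbf{105}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
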